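\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\z{\mathbb{Z}}
\def\ri{{\rm i}}
\def\re{{\rm e}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title[Uniqueness of symmetric genus-one helicoids]{A uniqueness theorem for the genus-one helicoid and its twisted periodic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to similarities, there is only one properly embedded minimal surface in $\r^3$ with genus one and one end which is symmetric with respect to the axis of its end. We obtain the same uniqueness for the genus-one helicoids invariant under a screw motion, whatever the twist angle. This was known only for the twist angle $2\pi$.
\end{abstract}

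\maketitle

\section{Introduction}

D. Hoffman, H. Karcher and F. Wei discovered that a handle can be added to the helicoid. They constructed an immersed example of genus one \cite{hkwb}, and an embedded example ${\mathcal H}_1$ which is invariant under a translation and has genus one in the quotient \cite{hkw}. Numerical work \cite{hwei} indicated that the two are joined by a family of surfaces invariant under screw motions.

Let ${\mathcal H}$ be the standard helicoid around the $x_3$-axis, and let $\mathsf s_k$ be the screw motion of ${\mathcal H}$ with angle $2\pi k$ and vertical displacement $2\pi k$. For $0<k<\infty$, a \emph{genus-one helicoid of twist $k$} is a connected, properly embedded, $\mathsf s_k$-invariant minimal surface whose quotient is a torus with two ends, each of them asymptotic to an end of ${\mathcal H}/\mathsf s_k$. A \emph{genus-one helicoid of twist $\infty$} is a properly embedded minimal surface with genus one and one end. Such a surface is asymptotic to a helicoid \cite{bb1}, which we take to be ${\mathcal H}$.

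Embedded examples were obtained by M. Weber, D. Hoffman and M. Wolf \cite{whw}, and by D. Hoffman and B. White \cite{hw1} with a variational method. By \cite[Theorem 1.2]{hw1}, for every $k\in(1/2,\infty]$ there is a genus-one helicoid of twist $k$ which contains the $x_3$-axis. The bound $1/2$ is sharp \cite{hw2}.

Much less is known about uniqueness. For $k=1$ it was proved in \cite{fm} and \cite{whw} for surfaces containing the axis and two horizontal lines. A. Alarc\'on, L. Ferrer and F. Mart\'{\i}n then showed that one symmetry is enough.

\begin{theorem}[\cite{afm}]\label{afm}
A genus-one helicoid of twist $1$ which is invariant under the rotation by $\pi$ about a vertical line is ${\mathcal H}_1$.
\end{theorem}

Later, J. Bernstein and C. Breiner \cite{bb2} proved that every genus-one helicoid is invariant under the rotation by $\pi$ about a normal line. To our knowledge there is no uniqueness result for any $k\neq1$, even assuming all the possible symmetries. The question is raised in \cite[Section 1]{hw1}, and it is pointed out in \cite{bb2} that it was not known whether the nonperiodic surfaces of \cite{whw} and \cite{hw1} coincide.

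In this paper we extend Theorem \ref{afm} to the whole range of twists, including the nonperiodic case.

\begin{theorem}\label{main}
Let $0<k\le\infty$. Up to rigid motions, there is at most one genus-one helicoid of twist $k$ which is invariant under the rotation by $\pi$ about a vertical line. Hence for $k>1/2$ there is exactly one, which we call ${\mathcal H}_k$.
\end{theorem}

In particular, the constructions of \cite{whw} and \cite{hw1} give the same surfaces. Together with \cite{bb2}, the theorem yields the following statement.

\begin{corollary}\label{cor}
Let $M\subset\r^3$ be a properly embedded minimal surface with genus one and one end. If $M$ contains a straight line, or if its symmetry group has more than two elements, then $M$ is similar to ${\mathcal H}_\infty$.
\end{corollary}

We have not been able to remove the symmetry hypothesis. The existence of genus-one helicoids without a vertical line of symmetry remains open, even for $k=1$.

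The proof is independent of Theorem \ref{afm}. Embeddedness and the vertical period condition reduce the Weierstrass data to a one-parameter family, and the horizontal period condition says that a certain complex number $P$ is real. Although $P$ is not explicit, a bilinear relation expresses $\Im(\overline P\,dP)$ by means of a theta function. With the help of the heat equation we deduce that $P$ turns monotonically about the origin. Finally, we show that it never leaves a half-plane.

Theta function data for these surfaces go back to \cite{bo,hwei,whw}, and the argument that places the axis on the surface comes from \cite{afm}. Our bilinear relation is in the spirit of the Lagrangian property of spaces of minimal surfaces found by J. P\'erez and A. Ros \cite{pr}.

\section{Preliminaries}

An oriented minimal surface with Gauss map $g$ and height differential $dh$ is parametrized by
$$X=\Re\int\Big(\frac12\Big(\frac1g-g\Big),\frac{\ri}2\Big(\frac1g+g\Big),1\Big)dh\;.$$
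The zeros of $dh$ are the zeros and poles of $g$, with the same order. Every closed curve $\gamma$ in the surface satisfies
\begin{equation}\label{periods}
\overline{\int_\gamma g\,dh}=\int_\gamma\frac{dh}g\;,\qquad \Re\int_\gamma dh=0\;.
\end{equation}
The data of ${\mathcal H}$ are $(\re^{\ri h},dh)$, $h\in\c$.

Let $\widetilde M$ be a genus-one helicoid of twist $k$. Put $M=\widetilde M/\mathsf s_k$ if $k<\infty$, and $M=\widetilde M$ otherwise. The forms $dh$ and $dg/g$, the function $|g|$, and the angle $\arg g-x_3$ (modulo $2\pi$) descend to $M$. We only need the following information about the ends, for which we refer to \cite{mr} if $k<\infty$ and to \cite{bb1} if $k=\infty$.
\begin{itemize}
\item[i)] $M$ is conformally a torus $T$ minus two points ($k<\infty$) or one point ($k=\infty$), and $dh$ and $dg/g$ are meromorphic on $T$.
\item[ii)] If $k<\infty$, then $\ri\,dh$ has simple poles at the ends, with residues $k$ and $-k$. If $k=\infty$, it has a double pole without residue.
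\item[iii)] The form $dg/g-\ri\,dh$ is holomorphic at the ends.
\end{itemize}
It follows that each horizontal section of $\widetilde M$ has exactly two divergent branches, and each branch has a limit direction.

We also need some classical facts about theta functions. Given $\omega>0$, set
$$\lambda=\omega+\frac{\ri\pi}2\;,\qquad \Lambda=\z\,\ri\pi+\z\lambda\;,\qquad r=\re^{-2\omega}\;,$$
$$\vartheta(t)=\sum_{n\ge0}(-1)^{n(n+1)/2}\,\re^{-\omega(2n+1)^2/4}\cosh\big((2n+1)t\big)\;.$$
The zeros of $\vartheta$ are simple and form the set $\omega+\Lambda$. Define
$$w=\frac{\vartheta'}{\vartheta}\;,\qquad z(u)=w\Big(u+\frac{\ri\pi}2\Big)\;,\qquad p=-w'\;.$$
The functions $w$ and $z$ are odd and real on $\r$. They have period $\ri\pi$, and they increase by $2$ under the translation by $\lambda$. Thus $z(t+\omega)=w(t)+2$. The poles of $z$ are the points of $\Lambda$, with residue $1$, and
\begin{equation}\label{fourier}
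z(u)=1+2\sum_{m\ge1}\frac{\re^{-2mu}-(-r)^m\re^{2mu}}{1-(-r)^m}\;,\qquad 0<\Re u<\omega\;.
\end{equation}
In particular,
\begin{equation}\label{mean}
\int_0^{\ri\pi}z(u\pm x)\,du=\int_0^{\ri\pi}w(u\pm x)\,du=\pm\ri\pi\;,\qquad 0<x<\omega\;.
\end{equation}

Let $\wp$ be the Weierstrass function of the rhombic lattice $\Lambda$. It is real exactly on the translates by $\Lambda$ of the two coordinate axes, so it takes no real value in the open rectangle
$${\mathcal R}=\{0<\Re u<\omega,\ 0<\Im u<\pi/2\}\;.$$
We have $p(t)=\wp(t+\omega)-\mu$ for a real constant $\mu$. Hence $p$ is even, $p''(0)>0$, $p'>0$ on $(0,\omega)$, and $p$ has a double pole at $\omega$. Moreover, there are real constants $c_0,c_1$ such that
\begin{equation}\label{ode}
p'^2=Z(p):=4p^3+12\mu p^2+2c_0p+c_1\;,\qquad p''=6p^2+12\mu p+c_0\;.
\end{equation}
Write $\partial=-4\,\partial/\partial\omega$. The heat equation $\partial\vartheta=\vartheta''$ gives
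\begin{equation}\label{heat}
\partial w=-p'+(w^2)'\;,\qquad \partial p=p''+2(wp)'\;.
\end{equation}

\begin{lemma}\label{lem:omega}
The set of those $\omega$ for which $p(0)<0$ is an interval $(\omega_0,\infty)$. On this interval $c_0>0$ and $c_1>0$.
\end{lemma}

\begin{proof}
If $p(0)=0$, then \eqref{heat} gives $\partial p(0)=p''(0)>0$. So $p(0)$ vanishes for at most one value of $\omega$. On the other hand,
$$p(0)=-\frac{1-9r-25r^3+49r^6+\cdots}{1-r-r^3+r^6+\cdots}$$
is negative for small $r$ and positive for $r=1/8$. This proves the first claim, and shows that $r<1/8$ when $\omega>\omega_0$.

For such $\omega$ the function $p$ has a zero $t_1\in(0,\omega)$, and $c_1=p'(t_1)^2>0$. The means of $p$ and $p''$ over the period $\ri\pi$ vanish, so $c_0$ is $-6$ times the mean of $p^2$. By \eqref{fourier},
$$\frac{c_0}{192}=-\sum_{m\ge1}\frac{m^2(-r)^m}{(1-(-r)^m)^2}\ \ge\ \frac r{(1+r)^2}-\frac{4r^2(1+r^2)}{(1-r^2)^5}\;.$$
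Here we have kept the first odd term and bounded all the even ones. For $r<1/8$, the first fraction on the right exceeds $3r/4$ and the second is less than $3r/5$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\widetilde M$ be a genus-one helicoid of twist $k$, invariant under the rotation by $\pi$ about a vertical line $R$. If $k<\infty$, this rotation commutes with $\mathsf s_k$. Otherwise their commutator would be a nontrivial horizontal translation preserving $\widetilde M$. This is impossible, because the set $\{|g|=1\}$ is nonempty and lies in a vertical cylinder. So in all cases the rotation induces an involution $S$ of $T$.

A regular horizontal section of $\widetilde M$ has exactly one noncompact component. The rotation preserves this curve and interchanges its two branches, so it fixes one of its points. Therefore $R\subset\widetilde M$. It follows that $S$ is antiholomorphic, that $S^*dh=\overline{dh}$, and that $|g\circ S|=1/|g|$. If $k<\infty$, then $S$ interchanges the ends.

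Since $\mathsf s_k$ changes heights, the fixed set of $S$ is a single circle. It is the projection of $R$, together with the end if $k=\infty$. Consequently $T$ is rhombic, and we may write
$$T=\c/\Lambda\;,\qquad S(u)=-\overline u\;,$$
for some $\omega>0$. The line $R$ corresponds to the imaginary axis.

Put $\kappa=1/k\ge0$. Given $\xi>0$, we shall always write
$$a=\kappa\xi\;,\qquad t_\pm=\xi\pm a\;,\qquad \langle F\rangle=\frac12\int_{-1}^1F(\xi+as)\,ds\;.$$
Thus $\langle F\rangle$ is the mean of $F$ on $[t_-,t_+]$, or the value $F(\xi)$ if $k=\infty$.

\begin{lemma}\label{lem:data}
Up to a rigid motion, the Weierstrass data of $\widetilde M$ are given on the complement of $\Lambda+[-a,a]$ by
\begin{equation}\label{data}
\ri h(u)=\xi\int_{-1}^1z(u+as)\,ds\;,\qquad g(u)=\re^{\ri h(u)}\,\frac{\vartheta(u-\xi)}{\vartheta(u+\xi)}\;,
\end{equation}
for some $\xi>0$ such that
\begin{equation}\label{V}
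t_+<\omega\;,\qquad \langle p\rangle=0\;.
\end{equation}
\end{lemma}

\begin{proof}
Write $\ri\,dh=f\,du$. Along $R$ the form $dh$ is real and does not vanish. Replacing $u$ by $-u$ if necessary, we have $f>0$ on the imaginary axis.

Suppose $k<\infty$. After an imaginary translation of $u$, the end with residue $k$ is $-a$ and the other end is $a$, for some $a\in(0,\omega)$. Since $\int_0^{\ri\pi}dh=2\pi k$, we get from \eqref{mean} that $f=k\,(z(u+a)-z(u-a))$. We put $\xi=ka$.

Suppose $k=\infty$, and place the end at $a=0$. Then $f=2\xi z'+c$ with $\xi>0$ and $c$ real. Condition \eqref{periods} on a cycle parallel to the imaginary axis gives $c=0$.

In both cases $f=\xi\int_{-1}^1z'(u+as)\,ds$. This is an even elliptic function of order two, real on $\r$. It tends to $-\infty$ as $u\downarrow a$, and $f(\omega)=f(\ri\pi/2)>0$. So its zeros are simple and lie at $\pm b$, with $a<b<\omega$. Let $\epsilon=\pm1$ be the order of $g$ at $b$. The order at $-b=S(b)$ is then $-\epsilon$. With $\eta=\omega-b$ we obtain
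\begin{equation}\label{eq:psi}
\frac{dg}g-\ri\,dh=\Big(\epsilon\big(w(u+\eta)-w(u-\eta)\big)+c'\Big)du\;.
\end{equation}
The constant $c'$ is real, because the left-hand side is imaginary along $R$. We now use embeddedness to prove that $c'=0$.

On the real axis, away from the ends and the zeros of $f$, both $x_3$ and $\arg g$ are locally constant. Thus the intervals of $\r$ between consecutive ends parametrize complete horizontal lines. Let $L\subset\widetilde M$ be a line parametrized by $(a,2\omega-a)$. It contains the points $V$ and $V'$ given by $u=b$ and $u=2\omega-b$, and it meets $R$ at $u=\omega$.

Consider the horizontal section of $\widetilde M$ that contains $L$. Its two divergent branches lie on $L$. Its only singular points are $V$ and $V'$, and at each of them $L$ is crossed orthogonally by one arc. Hence the branch that leaves $u=b$ upwards is a compact arc $\alpha$ which stays on one side of $L$ and ends at $V'$. The interior of $\alpha$ meets neither $R$ nor any horizontal line of $\widetilde M$. So in the $u$-plane $\alpha$ runs inside ${\mathcal R}$, from $b$ to $b'=\eta+\ri\pi/2\equiv-b$.

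The arc $\alpha$ and the segment of $L$ from $V'$ to $V$ form a planar Jordan curve with two convex right angles. The segment is parametrized by $[b',\ri\pi/2]$ followed by $[\omega,b]$. The vector $\re^{\ri\arg g}$ is normal to this curve. It always points to the same side of it, since it points into a fixed component of $\r^3\setminus\widetilde M$. At $V$, $\arg(u-b)$ passes from $0$ to $\pi/2$. At $V'$, $\arg(u-b')$ passes from $-\pi/2$ to $-\pi$. So $\arg g$ jumps by $\epsilon\pi/2$ at each corner. By the theorem of turning tangents the total rotation is $2\pi\epsilon$, and hence $\arg g$ varies by $\epsilon\pi$ along $\alpha$.

This variation is also the imaginary part of the integral of \eqref{eq:psi} along $\alpha$. Deform $\alpha$ onto the bottom, left and top sides of ${\mathcal R}$. The quarter circles around $b$ and $b'$ contribute $\epsilon\pi/2$ and $-\epsilon\pi/2$, and the horizontal pieces contribute nothing. The coefficient in \eqref{eq:psi} is even, so by \eqref{mean} the left side contributes $\epsilon\pi+c'\pi/2$. Thus $c'=0$.

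Finally, $|g|$ is single valued on $T$. Under the translation by $\lambda$, $\log|g|$ increases by $4\xi+4\epsilon\eta$. Hence $\epsilon=-1$ and $\eta=\xi$, so that
$$b=\omega-\xi\;.$$
This proves \eqref{data} up to a constant factor in $g$. The factor has modulus one because $|g|=1$ on $R$, so it amounts to a rotation. The conditions $a<b$ and $0=f(b)=-2\xi\langle p\rangle$ are \eqref{V}.
\end{proof}

It is easy to describe the solutions of \eqref{V}. For fixed $\omega$ and $\kappa$,
\begin{equation}\label{dxi}
\frac{\partial\langle p\rangle}{\partial\xi}=\frac{\langle tp'\rangle}{\xi}>0\;.
\end{equation}
Moreover, $\langle p\rangle$ tends to $p(0)$ as $\xi\to0$, and to $+\infty$ as $t_+\to\omega$. By Lemma \ref{lem:omega}, \eqref{V} has a solution if and only if $\omega>\omega_0$. The solution $\xi=\xi(\omega,\kappa)$ is unique and real analytic.

From now on we consider the data \eqref{data} for every $\omega>\omega_0$, with this value of $\xi$, whether or not they come from an embedded surface. On the complement of $\Lambda+[-a,a]$, the function $g$ is $\Lambda$-periodic and the forms $g\,dh$ and $dh/g$ are holomorphic. In addition,
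\begin{equation}\label{sym}
g(-u)=\frac1{g(u)}\;,\quad h(-u)=-h(u)\;,\quad g(\overline u)=\overline{g(u)}\;,\quad h(\overline u)=-\overline{h(u)}\;.
\end{equation}
Let $\gamma_1$ and $\gamma_2$ be the segments from $\omega$ to $\ri\pi/2$ and from $\omega$ to $-\ri\pi/2$. They are closed curves in $T$. Define
$$P=\int_{\gamma_1}g\,dh\;,\qquad {\mathcal E}=2\xi\langle w\rangle\;.$$
Both are real analytic functions of $\omega>\omega_0$ and $\kappa\ge0$. By \eqref{sym} and the periodicity of $z$,
\begin{equation}\label{eq:P}
\int_{\gamma_j}\frac{dh}g=\int_{\gamma_j}g\,dh\;,\qquad \int_{\gamma_2}g\,dh=-\overline P\;,\qquad \int_{\gamma_j}dh=4\ri\xi\;.
\end{equation}
For the data of $\widetilde M$, the last equality shows that $\gamma_1$ lifts to a closed curve in $\widetilde M$. Then \eqref{periods} gives
\begin{equation}\label{H}
\Im P=0\;.
\end{equation}

We shall prove that, for fixed $k$, at most one $\omega$ satisfies \eqref{H}. A dot will denote the total derivative $-4\,d/d\omega$ along the curve $\xi=\xi(\omega,\kappa)$, with $k$ fixed.

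\begin{lemma}\label{lem:bilinear}
$\Im(\overline P\dot P)=2\pi\dot{\mathcal E}$.
\end{lemma}

\begin{proof}
By continuity in $\kappa$, we may assume that $k$ is finite and not an integer. Let $\Pi$ be the rhombus with vertices $\pm\omega,\pm\ri\pi/2$. Write $g=\re^{\ri h+\phi}$ near the slit $[-a,a]$, with $\phi$ holomorphic and real on the slit. Then $\phi(\mp a)=\pm{\mathcal E}/k$.

We first choose a primitive of $g\,dh$. At the end $\mp a$, let $k'=\pm k$ and take the local coordinate $\zeta$ such that $\re^{\ri h}=\zeta^{k'}$. Since $k'\notin\z$, termwise integration gives a primitive of the form $\re^{\ri h}y_\mp$, with $y_\mp$ holomorphic at that end. The functions $y_\mp$ solve $y'+fy=-\ri f\re^\phi$, so they extend along the open slit.

The two primitives differ by a constant $c$ on the upper side of the slit, and by $\re^{2\pi\ri k}c$ on the lower side. These constants are equal, because $\int_{\partial\Pi}g\,dh=0$. Hence $c=0$. We have obtained a primitive $G$ of $g\,dh$ on $\Pi\setminus[-a,a]$ such that $\re^{-\ri h}G$ is holomorphic across the closed slit. The function $\widetilde G(u)=-G(-u)$ is a primitive of $dh/g$ such that $\re^{\ri h}\widetilde G$ has the same property.

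Taking the derivatives at fixed $u$, consider the form
$$\Upsilon=\dot G\,d\widetilde G+\dot{\widetilde G}\,dG-2\dot h\,dh\;.$$
The jump of $h$ across the slit does not depend on $\omega$. So $\Upsilon$ is single valued and meromorphic on $\Pi$, with poles only at $\pm a$. The identity
\begin{equation}\label{null}
dG\,d\widetilde G=dh^2
\end{equation}
shows that $\Upsilon$ does not change if we differentiate with any other local coordinate held fixed, even one that depends on $\omega$.

At an end we hold $\zeta$ fixed. Let $\phi_0$ be the value of $\phi$ there. Then $\dot h=0$, and
$$G=-\ri\zeta^{k'}\re^{\phi_0}(1+O(\zeta))\;,\qquad \widetilde G=\ri\zeta^{-k'}\re^{-\phi_0}(1+O(\zeta))\;.$$
So the residue of $\Upsilon$ is $-2k'\dot\phi_0=-2\dot{\mathcal E}$ at each end, and
$$\int_{\partial\Pi}\Upsilon=-8\pi\ri\,\dot{\mathcal E}\;.$$

Now let $\lambda_j$ be the displacement along $\gamma_j$, and let $P_j$ and $H_j$ be the periods of $g\,dh$ and $dh$ on $\gamma_j$. Differentiating $G(u+\lambda_j)=G(u)+P_j$ we get
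$$\dot G(u+\lambda_j)=\dot G(u)+\dot P_j-\dot\lambda_jG'(u)\;,$$
and similarly for $\widetilde G$ and $h$. The terms containing $\dot\lambda_j$ cancel in $\Upsilon$, by \eqref{null}. Thus the translation by $\lambda_j$ changes $\Upsilon$ by $\dot P_j(dG+d\widetilde G)-2\dot H_j\,dh$. Pairing the opposite sides of $\Pi$ and using \eqref{eq:P}, we find
$$\int_{\partial\Pi}\Upsilon=2(\dot P_1P_2-\dot P_2P_1)-2(\dot H_1H_2-\dot H_2H_1)=-4\ri\Im(\overline P\dot P)\;.$$
The lemma follows by comparing the two values.
\end{proof}

\begin{lemma}\label{lem:E}
$\dot{\mathcal E}<0$ for all $\omega>\omega_0$.
\end{lemma}

\begin{proof}
By \eqref{V}, $w$ takes the same value $W$ at $t_+$ and $t_-$, and
$$\langle(wF)'\rangle=W\langle F'\rangle$$
for every smooth $F$. This also holds for $k=\infty$, where $w'(\xi)=0$. Using this rule and \eqref{heat}, we obtain the partial derivatives
$$\frac{\partial{\mathcal E}}{\partial\xi}=2\langle(tw)'\rangle=2W\;,\qquad \partial{\mathcal E}=-2\xi\langle p'\rangle\;,\qquad \partial\langle p\rangle=\langle p''\rangle+2W\langle p'\rangle\;.$$
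The last one and \eqref{dxi} determine $\dot\xi$. We arrive at
$$\dot{\mathcal E}=-\frac{2\xi}{\langle tp'\rangle}\,\Delta\;,\qquad \Delta=\langle p'\rangle\langle tp'\rangle+W\langle p''\rangle+2W^2\langle p'\rangle\;.$$
We have to prove that $\Delta>0$. Let $t_1$ be the zero of $p$ in $(0,\omega)$. The function $w$ increases from $0$ on $[0,t_1]$, and decreases to $-\infty$ on $[t_1,\omega)$.

\smallskip
\emph{Case $1\le k\le\infty$.} Here $0\le t_-\le t_1$, so $W\ge0$. Clearly $\langle p'\rangle>0$. Also $\langle p''\rangle=6\langle p^2\rangle+c_0>0$, by \eqref{ode}, \eqref{V} and Lemma \ref{lem:omega}. Thus $\Delta>0$.

\smallskip
\emph{Case $k<1$.} Write $[F]=F(t_+)-F(t_-)$. Then $\langle F'\rangle=[F]/2a$, and $\langle tp'\rangle=[tp]/2a$ by \eqref{V}. Since $t_\pm=(k\pm1)a$, we get
$$4a\Delta=k[p]^2+[\Psi]\;,\qquad \Psi=p^2+2wp'+4w^2p\;.$$
The function $\Psi$ is even. So it suffices to prove that $\Psi(t_+)>\Psi(t_0)$, where $t_0=-t_-\in(0,t_+)$.

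Put $\rho=w(t_0)=-w(t_+)$. If $\rho\le0$, then $w(t_+)<w(t_0)\le0$, a contradiction. Hence $\rho>0$, and there is $t_*\in[t_1,t_+)$ with $w(t_*)=\rho$.

We claim first that $\Psi(t_*)\ge\Psi(t_0)$. We may assume that $t_0\ne t_*$, so that $t_0<t_1<t_*$ and $\int_{t_0}^{t_*}p\,dt=0$. By \eqref{ode},
$$p'(t_*)-p'(t_0)=\int_{t_0}^{t_*}(6p^2+c_0)\,dt>0\;,$$
and, using $p$ as variable on each side of $t_1$,
$$\int_0^{|p(t_0)|}\frac{x\,dx}{\sqrt{Z(-x)}}=\int_0^{p(t_*)}\frac{x\,dx}{\sqrt{Z(x)}}\;.$$
As $Z(x)-Z(-x)=8x^3+4c_0x>0$ for $x>0$, it follows that $p(t_*)>|p(t_0)|$. So each of the three terms of $\Psi$ is larger at $t_*$ than at $t_0$.

It remains to see that $\Psi(t_+)>\Psi(t_*)$. On $(t_1,\omega)$ we take $w$ as variable, with $dw=-p\,dt$. From \eqref{ode} we obtain
$$\frac{d\Psi}{dw}=-2w\chi\;,\qquad \chi=2p+12\mu+\frac{c_0+2wp'}p\;.$$
Since $p'^2-pp''=-2p^3+c_0p+c_1$, a second differentiation gives
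$$\frac{d\chi}{dw}=\frac{c_0p'}{p^3}-4w+2w\,j\;,\qquad j=\frac{c_0p+c_1}{p^3}\;.$$
By Lemma \ref{lem:omega}, the term $c_0p'/p^3$ is positive and $j$ decreases with $p$. Hence $j$ increases with $w$. For $0<y<\rho$ it follows that
$$\chi(y)-\chi(-y)>\int_0^y2x\,\big(j(x)-j(-x)\big)\,dx>0\;.$$
Therefore
$$\Psi(t_+)-\Psi(t_*)=\int_0^\rho2y\,\big(\chi(y)-\chi(-y)\big)\,dy>0\;.$$
This completes the proof.
\end{proof}

The two previous lemmas say that $P$ turns about the origin in a fixed sense. Next we check that it cannot turn too far.

\begin{lemma}\label{lem:sign}
$\Re P<0$ for all $\omega>\omega_0$.
\end{lemma}

\begin{proof}
On ${\mathcal R}$ write $\log g=\ri h+\phi$, where $\phi$ is the branch of the logarithm of $\vartheta(u-\xi)/\vartheta(u+\xi)$ that vanishes at $0$. Put $x_3=\Re h$ and $\psi=\Im\phi$, so that $\arg g=x_3+\psi$. On the bottom side of ${\mathcal R}$ we have
\begin{equation}\label{bottom}
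x_3=\begin{cases}-\pi k&\text{on }(0,a),\\ 0&\text{on }(a,\omega),\end{cases}\qquad
\psi=\begin{cases}0&\text{on }(0,b),\\ \pi&\text{on }(b,\omega).\end{cases}
\end{equation}
If $k=\infty$, the interval $(0,a)$ is empty and $x_3=2\xi\Im z$ is negative near $0$.

On the vertical sides $|g|=1$. The involution $I(u)=\lambda-u$ preserves ${\mathcal R}$. By \eqref{mean}, $\psi(\ri\pi/2)=-\pi=-\psi(\omega)$. Together with \eqref{sym}, this shows that $x_3$, $\psi$ and $\log g$ change sign under $I$. In particular, they vanish at the center $u_0=\lambda/2$.

The derivatives of $x_3$ and $\psi$ with respect to $\Re u$ are $\Im f$ and $\Im\phi'$. Both $f$ and $\phi'$ are even elliptic functions of order two which are real on $\r$, so they are real M\"obius transforms of $\wp$. Hence their imaginary parts vanish on the vertical sides and nowhere in ${\mathcal R}$. Looking at the poles $a$ and $b$, we see that they are positive. Thus $x_3$ and $\psi$ are strictly increasing in $\Re u$.

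Let ${\mathcal R}^-$ be the lower half of ${\mathcal R}$. For $F=-x_3$ or $F=\psi$, consider the harmonic function $F(u)+F(\omega-\overline u)$ on ${\mathcal R}^-$. It is bounded below, it vanishes on the top side, and it has zero normal derivative on the vertical sides. On the bottom side it is nonnegative by \eqref{bottom}, and it is not identically zero in ${\mathcal R}^-$. By the maximum principle it is positive. So $x_3<0<\psi$ at the points of ${\mathcal R}^-$ with $\Re u=\omega/2$.

Consequently, a point of ${\mathcal R}^-$ where $x_3\ge0$ has $\Re u>\omega/2$, and so $\psi>0$ there. We conclude that
\begin{equation}\label{neg}
x_3<0\quad\text{on}\quad{\mathcal R}^-\cap\{\arg g=0\}\;.
\end{equation}

Since $\arg g$ has positive derivative with respect to $\Re u$, its level curve through $u_0$ is a regular graph over the variable $\Im u$. Follow this curve downwards from $u_0$. By the Cauchy--Riemann equations, $g$ increases strictly from the value $1$ along it. The curve cannot accumulate at a point of the vertical sides where $|g|=1$. By \eqref{bottom}, it can only accumulate on $[a,b]$.

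It cannot accumulate at $a$ or $b$ either. Indeed, $1/g$ is a local coordinate at $b$ which is real on $\r$. So is $g^{-1/k}$ at $a$, or $1/\log g$ if $k=\infty$. Hence $\arg g\neq0$ in ${\mathcal R}$ near these two points. Thus the curve ends at a point $u_*\in(a,b)$. Call it $C$, oriented from $u_*$ to $u_0$.

Deform $\gamma_1$ into the path formed by $[\omega,u_*]$, $C$, and the images of these two arcs under $I$, reversed. The form $g\,dh$ is imaginary on the horizontal pieces, and $x_3$ vanishes at both ends of $C$. Therefore
$$\Re P=\int_C\Big(g+\frac1g\Big)dx_3=-\int_Cx_3\,d\Big(g+\frac1g\Big)\;.$$
The function $g+1/g$ decreases along $C$, so the last expression is negative by \eqref{neg}.
\end{proof}

We can now finish the proof of the theorem. By Lemmas \ref{lem:bilinear}, \ref{lem:E} and \ref{lem:sign}, the quotient $\Im P/\Re P$ is well defined on $(\omega_0,\infty)$ and
\begin{equation}\label{final}
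\frac d{d\omega}\Big(\frac{\Im P}{\Re P}\Big)=-\frac{\pi\dot{\mathcal E}}{2(\Re P)^2}>0\;.
\end{equation}
Hence at most one $\omega$ satisfies \eqref{H}. This value determines $\xi$ and, by Lemma \ref{lem:data}, it determines $\widetilde M$ up to a rigid motion. Existence for $k>1/2$ is \cite[Theorem 1.2]{hw1}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
After a similarity, $M$ is asymptotic to ${\mathcal H}$. Its symmetry group is then a finite group of symmetries of ${\mathcal H}$. So it lies in a group of order four, formed by the identity and the rotations by $\pi$ about the $x_3$-axis and two horizontal lines (see \cite[Section 1]{hw1}).

By \cite[Theorem 1.1]{bb2}, $M$ has a nontrivial symmetry that preserves its orientation. A straight line in $M$ provides a symmetry that reverses it. Under either hypothesis the group therefore has order four and contains the rotation about the $x_3$-axis. Theorem \ref{main} applies.
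\end{proof}

\begin{remark}
By \eqref{final} and the implicit function theorem, the parameters $\omega$ and $\xi$ of ${\mathcal H}_k$ are real analytic functions of $1/k\in[0,2)$. So the surfaces ${\mathcal H}_k$ form a single analytic arc, which ends at ${\mathcal H}_\infty$.
\end{remark}

\end{document}
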